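\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb,mathrsfs}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{mtheorem}{Theorem}
\renewcommand{\themtheorem}{\Alph{mtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\VS}{\mathscr{V}}
\newcommand{\XC}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Negatively curved submanifolds in linear codimension]{Closed negatively curved submanifolds in linear codimension, and dimension reduction for jets}
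\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a constant factor, the least dimension of a Euclidean space that contains a closed $n$-dimensional submanifold of strictly negative sectional curvature. The Chern--Kuiper--Otsuki theorem gives the lower bound $2n$, while the isometric embedding theorems give an upper bound quadratic in $n$. We show that the true order is linear, even if the curvature is required to be almost constant. The proof combines theta series on arithmetic hyperbolic manifolds with a Johnson--Lindenstrauss theorem for $2$-jets which is almost insensitive to the volume.
\end{abstract}
\maketitle

\section{Introduction}

A theorem of Chern--Kuiper \cite{Chern-Kuiper} and Otsuki \cite{Otsuki}, extending a result of Tompkins \cite{Tompkins}, states that a closed Riemannian $n$-manifold of nonpositive sectional curvature has no smooth isometric immersion into $\RR^{2n-1}$. The product of $n$ circles in $\RR^{2n}$ shows that this is sharp.

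For strictly negative curvature there is no such example at hand. Let $e(n)$, for $n\geq 2$, be the least $N$ such that $\RR^N$ contains a closed smooth $n$-dimensional submanifold whose sectional curvatures are all negative. Chern asked whether $e(2)=4$. This is part of Problem~12 on Hirzebruch's list of 1954 (see \cite{Kotschick}), and Rozendorn \cite{Rozendorn} answered it affirmatively. Products of Rozendorn's surfaces have planes of zero curvature, so they say nothing about $e(n)$ for larger $n$.

An upper bound comes from applying Nash's theorem \cite{Nash} to a closed hyperbolic manifold. With the improvements of Gromov \cite{Gromov-PDR} and G\"unther \cite{Gunther}, this gives
\[
2n\ \leq\ e(n)\ \leq\ \tfrac12 n^2+O(n).
\]
We know of no published upper bound of smaller order. Hyperbolic space $\HH^n$ itself has isometric immersions in linear dimension, by work of Blanu\v{s}a \cite{Blanusa} and Henke \cite{Henke}, but these do not descend to closed quotients. Our first main theorem shows that the lower bound has the correct order of growth.

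\begin{mtheorem}\label{thm-A}
For every $\eps\in(0,1)$ there is a constant $C$ with the following property. For every $n\geq 2$ there are closed hyperbolic $n$-manifolds $M$ of arbitrarily large volume, and smooth embeddings $f:M\to\RR^N$ with $N\leq Cn$, such that
\begin{enumerate}[(1)]
\item all sectional curvatures of $f(M)$ lie in $(-1-\eps,-1+\eps)$;
\item $|f|$, and $|df(u)|$ for every unit tangent vector $u$, lie in $(1-\eps,1+\eps)$;
\item all normal curvatures of $f(M)$ are less than $\sqrt5+\eps$.
\end{enumerate}
In particular, $2n\leq e(n)\leq C_0n$ for an absolute constant $C_0$.
\end{mtheorem}

Our constant $C_0$ is very large, and we do not decide whether $e(n)=2n$.

It is not hard to find maps with properties (1)--(3) into a space of huge dimension. We obtain them from Siegel's theta series \cite{Siegel}, as periodic approximations to a classical isometric immersion of $\HH^n$ into Hilbert space (compare \cite{Faraut-Harzallah}). By the Gauss equation, curvature is determined by the inner products of first and second derivatives, so one would like to lower the dimension by a random projection, as Johnson and Lindenstrauss do in \cite{JL}. Random linear maps are also behind Gromov's immersions with small normal curvature, which live in dimension $20n^2$ \cite{Gromov-lectures}. However, the estimates for a single projection of a manifold of volume $V$ involve $\log V$ dimensions \cite{Baraniuk-Wakin, Clarkson}, which for our manifolds is worse than quadratic. Our second main theorem removes most of this loss. The notation $\partial_\alpha$, for covariant derivatives along unit vectors, is explained in Definition~\ref{def-site}.

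\begin{mtheorem}\label{thm-B}
For every $A\geq1$ and $\eps\in(0,1)$ there is a constant $C$ with the following property. Let $M$ be a closed hyperbolic $n$-manifold of injectivity radius at least $R\geq C$, which is covered by $V$ unit balls. Let $\varphi:M\to\RR^q$ be a smooth map such that
\begin{equation}\label{decay}
|\langle\partial_\alpha\varphi(s),\partial_\beta\varphi(s')\rangle|\leq Ae^{-d(s,s')}
\end{equation}
for all words $\alpha,\beta$ and all sites with $d(s,s')\leq R$. Then for every integer
\[
N\geq C\Big(n+\log R+\frac{\log V}{R^2}\Big)
\]
there is a smooth map $f:M\to\RR^N$ such that
\[
|\langle\partial_\alpha f(s),\partial_\beta f(s)\rangle-\langle\partial_\alpha\varphi(s),\partial_\beta\varphi(s)\rangle|\leq\eps
\]
for all sites $s$ and all words $\alpha,\beta$ of length at most $2$.
\end{mtheorem}

The map $f$ is not a linear image of $\varphi$. We start from one random projection and repair it, scale by scale, by blending in new projections near the places where it fails. We use the Lov\'asz local lemma to escape a dependence on size, as Krauthgamer--Lee \cite{Krauthgamer-Lee} and Naor--Neiman \cite{Naor-Neiman} do for metric embeddings. The organization of defects in a tree of scales is borrowed from renormalization arguments such as those of G\'acs \cite{Gacs} and Sznitman \cite{Sznitman}. The two difficulties specific to our setting are that balls grow exponentially, and that the errors of successive repairs must not add up.

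\section{Curvature from inner products}

For a smooth vector-valued map $f$ on a Riemannian manifold, $\nabla^rf$ denotes the $r$-th covariant derivative, and $\|\nabla^rf(x)\|$ is the maximum of $|\nabla^rf(u_1,\dots,u_r)|$ over unit vectors at $x$. An \emph{absolute} constant is one that depends on nothing, in particular not on $n$.

\begin{definition}\label{def-site}
A \emph{site} $s=(x;u_1,u_2,u_3)$ consists of a base point $x$ and three unit tangent vectors at $x$, not necessarily orthogonal or distinct. The distance $d(s,s')$ between sites is the distance between their base points. A \emph{word} is a sequence $\alpha=(\alpha_1,\dots,\alpha_r)$ in $\{1,2,3\}$ of length $0\leq r\leq3$, and we put
\[
\partial_\alpha f(s)=\nabla^rf(u_{\alpha_1},\dots,u_{\alpha_r}).
\]
\end{definition}

There are $40$ words. The Leibniz rule expresses $\partial_\alpha(af)$ as the sum of the $2^r$ products $\partial_{\alpha'}a\,\partial_{\alpha''}f$ over complementary subwords of $\alpha$.

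Our model is the kernel
\[
\kappa(x,y)=\frac{1}{\cosh d(x,y)},\qquad x,y\in\HH^n.
\]
We write $\kappa_{\alpha\beta}(s,s')$ for the result of applying $\partial_\alpha$ at $s$ in the first variable and $\partial_\beta$ at $s'$ in the second. This also makes sense on a hyperbolic manifold, for sites closer than the injectivity radius.

\begin{lemma}\label{lem-kernel}
There is an absolute constant $A_0$ such that $|\kappa_{\alpha\beta}(s,s')|\leq A_0e^{-d(s,s')}$, and $\|\nabla^r\log\cosh d(\cdot,y)\|\leq A_0$ for $r=1,2,3$.
\end{lemma}
\begin{proof}
In the hyperboloid model with Lorentz form $B$, we have $\cosh d(x,y)=-B(x,y)$. The restriction $l$ of a linear function to the hyperboloid satisfies $\nabla^2l=l\,g$, where $g$ is the metric. Hence every mixed derivative of $\cosh d$ along unit vectors is a number in $[-1,1]$ times one of
\[
B(x,y),\quad B(u,y),\quad B(x,v),\quad B(u,v),
\]
with $u$ and $v$ unit tangent vectors at $x$ and $y$. Each of these is at most $\cosh d(x,y)$ in absolute value. Both claims now follow from the chain rule.
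\end{proof}

\begin{lemma}\label{lem-gauss}
For every $\eps\in(0,1)$ there is $\delta>0$, independent of $n$, with the following property. Let $M$ be a hyperbolic $n$-manifold and $f:M\to\RR^N$ a smooth map with
\[
|\langle\partial_\alpha f(s),\partial_\beta f(s)\rangle-\kappa_{\alpha\beta}(s,s)|\leq\delta
\]
for all sites and all words of length at most $2$. Then $f$ is an immersion satisfying (1)--(3) of Theorem~\ref{thm-A}.
\end{lemma}
\begin{proof}
In normal coordinates at $x$, modulo terms of degree at least three in $a$ or in $a'$, the law of cosines gives
\[
\kappa(\exp a,\exp a')=1-\tfrac12|a|^2-\tfrac12|a'|^2+a\cdot a'+\tfrac14|a|^2|a'|^2+(a\cdot a')^2 .
\]
Let $u,v$ be orthonormal vectors at $x$. Reading off coefficients, we find that the following equations hold up to an error of at most $\delta$:
\begin{gather*}
|f|^2=|df(u)|^2=1,\qquad \langle df(u),df(v)\rangle=0,\qquad |\nabla^2f(u,u)|^2=5,\\
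\langle\nabla^2f(u,u),\nabla^2f(v,v)\rangle=1,\qquad |\nabla^2f(u,v)|^2=2.
\end{gather*}
Moreover $|\langle\nabla^2f(u_1,u_2),df(u_3)\rangle|\leq\delta$ for all unit vectors $u_1,u_2,u_3$. For $\delta\leq1/2$ it follows that $f$ is an immersion, and that the component of $\nabla^2f(u_1,u_2)$ tangent to the image has length at most $2\delta$. The normal component is the second fundamental form $\mathrm{II}(u_1,u_2)$. By the Gauss equation, the curvature of the plane spanned by $df(u)$ and $df(v)$ is
\[
\frac{\langle \mathrm{II}(u,u),\mathrm{II}(v,v)\rangle-|\mathrm{II}(u,v)|^2}{|df(u)\wedge df(v)|^2}=-1+O(\delta).
\]
The normal curvature in the direction $df(u)$ is $|\mathrm{II}(u,u)|/|df(u)|^2=\sqrt5+O(\delta)$. The implied constants are absolute.
\end{proof}

We will also use that a ball $B(r)$ of radius $r$ in $\HH^n$ satisfies
\begin{equation}\label{volume}
\omega_nr^n\leq\vol B(r)\leq\omega_n\,r\sinh^{n-1}r\leq\omega_ne^{nr},
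\end{equation}
where $\omega_n$ is the volume of the Euclidean unit ball.

\section{Theta maps of arithmetic manifolds}

In this section we construct the manifolds and maps to which Theorem~\ref{thm-B} will be applied. The manifolds are the standard ones (see \cite{Borel}). We give full proofs because we need the dependence on $n$.

\begin{proposition}\label{prop-theta}
There is an absolute constant $A_1$ with the following property. For all $n\geq2$ and $R\geq 8(n+1)^2$ there are a closed hyperbolic $n$-manifold $M$ and a smooth map $\varphi:M\to\RR^q$, for some $q$, such that
\begin{itemize}
\item[(i)] $M$ has injectivity radius at least $2R$ and is covered by at most $e^{5R^2}$ unit balls, and
\item[(ii)] for all words $\alpha,\beta$ and all sites with $d(s,s')\leq R$,
\[
|\langle\partial_\alpha\varphi(s),\partial_\beta\varphi(s')\rangle-\kappa_{\alpha\beta}(s,s')|\leq A_1e^{-R}.
\]
\end{itemize}
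\end{proposition}

Throughout this section $D=2n+2$, so that $R\geq 2D^2$.

\subsection{The manifolds}
Let $\Lambda=\ZZ[\sqrt2]^{n+1}$, with the $\ZZ[\sqrt2]$-valued form
\[
B(v,w)=-\sqrt2\,v_0w_0+v_1w_1+\dots+v_nw_n .
\]
The two real embeddings of $\ZZ[\sqrt2]$ make $\Lambda$ a lattice of rank $D$ in $\VS=\VS_1\oplus\VS_2$. Here $\VS_1=\RR^{n+1}$ carries the Lorentz form $B$, and $\VS_2=\RR^{n+1}$ carries the conjugate form $B'$, which is positive definite. We view $\HH^n$ as the space of negative lines in $\VS_1$, represented by vectors with $B(x,x)=-1$.

Let $\Gamma$ be the group of $\ZZ$-linear automorphisms of $\Lambda$ preserving $B$. Since $B$ is nondegenerate, they are $\ZZ[\sqrt2]$-linear, and so they act isometrically on $\VS_1$, $\VS_2$ and $\HH^n$. Each $x\in\HH^n$ defines a Euclidean norm on $\VS$ by
\[
|(v,w)|_x^2=B(v,v)+2B(v,x)^2+B'(w,w),
\]
and $|\gamma\,\cdot|_{\gamma x}=|\cdot|_x$ for $\gamma\in\Gamma$. Light-cone coordinates in the plane spanned by $x$ and $y$ show that the eigenvalues of $|\cdot|_y^2$ relative to $|\cdot|_x^2$ are
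\begin{equation}\label{eigen}
e^{2d(x,y)},\ e^{-2d(x,y)},\ 1,\ \dots,\ 1 .
\end{equation}
In particular all these norms define the same volume on $\VS$. For this volume $\covol\Lambda=\sqrt2\,(2\sqrt2)^{n+1}$, which lies between $1$ and $2^D$.

\begin{lemma}\label{lem-basis}
For every $x\in\HH^n$, all nonzero $v\in\Lambda$ satisfy $|v|_x\geq1$, and $\Lambda$ has a $\ZZ$-basis $e_1,\dots,e_D$ with $|e_i|_x\leq P:=e^{D^2}$.
\end{lemma}
\begin{proof}
For $v\neq0$ the number $B(v,v)$ is a nonzero algebraic integer, because its conjugate is positive. So it or its conjugate has absolute value at least $1$, and $|v|_x^2$ dominates both. By reduction theory, every Euclidean lattice of rank $D$ has a basis with $\prod|e_i|\leq2^{D(D-1)/4}\covol$, see \cite[(1.8)]{LLL}. In our case this product is at most $P$, and each factor is at least $1$.
\end{proof}

Let $m=\lceil e^{5R}\rceil$, let $\Gamma(m)$ be the kernel of the action of $\Gamma$ on $\Lambda/m\Lambda$, and put $M=\Gamma(m)\backslash\HH^n$.

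\begin{proof}[Proof of Proposition~\ref{prop-theta}(i)]
Choose for each $x$ a basis as in Lemma~\ref{lem-basis}. If $1\neq\gamma\in\Gamma(m)$, then some $\gamma e_i-e_i$ is a nonzero element of $m\Lambda$. By \eqref{eigen},
\[
m\leq|\gamma e_i-e_i|_x\leq2Pe^{d(x,\gamma x)},
\]
so $d(x,\gamma x)\geq4R$. Thus $M$ is a manifold of injectivity radius at least $2R$.

The numbers $B(e_i,e_j)$ and their conjugates are at most $P^2$ in absolute value. Hence at most $(3P^2)^{2D^2}\leq e^{5D^4}$ matrices $(B(e_i,e_j))$ occur. If $x$ and $y$ give the same matrix, the map $\gamma$ sending the basis at $x$ to the basis at $y$ lies in $\Gamma$. The two Gram matrices of the latter basis, for the norms $|\cdot|_y$ and $|\cdot|_{\gamma x}$, have determinant at least $1$ and eigenvalues at most $DP^2\leq e^{3D^2}$. Their eigenvalues are therefore at least $e^{-3D^2(D-1)}$, and \eqref{eigen} gives $d(\gamma x,y)\leq2D^3$.

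So $\Gamma\backslash\HH^n$ is covered by $e^{5D^4}$ balls of radius $2D^3$. By \eqref{volume}, each of them is covered by at most $e^{2D^4}$ unit balls. As $\Gamma(m)$ has index at most $m^{D^2}$, the manifold $M$ is compact and is covered by at most $\exp(7D^4+6D^2R)\leq e^{5R^2}$ unit balls.
\end{proof}

\subsection{The maps}
For $v\in\VS$ put $h_x(v)=\exp(-\frac\pi2|v|_x^2)$. By \eqref{eigen}, the form $\frac12(|\cdot|_x^2+|\cdot|_y^2)$ has determinant $\cosh^2d(x,y)$, so
\begin{equation}\label{integral}
\int_{\VS}h_x(v)h_y(v)\,dv=\kappa(x,y).
\end{equation}
Let $t=e^{3R}$, and define $\varphi:\HH^n\to\RR^{\Lambda/m\Lambda}$ by
\[
\varphi_\mu(x)=\Big(\frac{\covol\Lambda}{t^D}\Big)^{1/2}\ \sum_{v\in\mu}h_x(v/t),\qquad\mu\in\Lambda/m\Lambda .
\]
This map is invariant under $\Gamma(m)$, so it descends to $M$.

\begin{proof}[Proof of Proposition~\ref{prop-theta}(ii)]
Lift $s$ and $s'$ to sites at points $x,y\in\HH^n$ at distance $d\leq R$. Let $h_\alpha(v)$ be the result of applying $\partial_\alpha$ at $s$ to the function $x\mapsto h_x(v)$, and define $h'_\beta(v)$ in the same way at $s'$. Then $h_\alpha$ is $h_x$ times a polynomial, of degree at most $6$ and with absolutely bounded coefficients, in the linear forms $B(\cdot,x)$ and $B(\cdot,u_i)$. These forms have norm $1$ for $|\cdot|_x$. With $\lesssim$ denoting inequality up to an absolute constant, it follows that
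\[
|h_\alpha(v)|+|dh_\alpha(v)|_x\lesssim e^{-|v|_x^2},\qquad |h'_\beta(v)|+|dh'_\beta(v)|_y\lesssim e^{-|v|_y^2},
\]
where the differentials are taken in $v$. Similar bounds hold in every order, so we may differentiate the series and the integral \eqref{integral}. We get
\[
\langle\partial_\alpha\varphi(s),\partial_\beta\varphi(s')\rangle=\frac{\covol\Lambda}{t^D}\sum_{v-w\in m\Lambda}h_\alpha(v/t)\,h'_\beta(w/t),
\]
where $v$ and $w$ run over $\Lambda$, and $\int h_\alpha h'_\beta=\kappa_{\alpha\beta}(s,s')$.

The terms with $v=w$ form a Riemann sum for this integral. By Lemma~\ref{lem-basis} we can take cells of $|\cdot|_x$-diameter at most $DP/t\leq1$, and two points $v,v'$ of one cell satisfy $|v'|_x^2\geq\frac12|v|_x^2-1$. Since $|d(h_\alpha h'_\beta)(v)|_x\lesssim e^de^{-|v|_x^2}$, the error of the Riemann sum is
\[
\lesssim\frac{DP}{t}\,e^d\int_{\VS} e^{-|v|_x^2/2}\,dv=\frac{DP}{t}\,e^d(2\pi)^{D/2}\leq e^{2D^2-2R}\leq e^{-R}.
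\]

In the remaining terms $m\leq|v-w|_x\leq|v|_x+e^d|w|_y$, and therefore
\[
\frac{|v|_x^2+|w|_y^2}{t^2}\geq\frac{m^2e^{-2d}}{2t^2}\geq\frac{e^{2R}}2 .
\]
Comparison with an integral over the same cells gives
\[
\sum_{v\in\Lambda}e^{-|v|_x^2/(2t^2)}\lesssim\frac{t^D(4\pi)^{D/2}}{\covol\Lambda},
\]
and likewise at $y$. So the remaining terms contribute $\lesssim(4\pi t)^D\exp(-e^{2R}/4)\leq e^{-R}$.
\end{proof}

\section{Blending with random projections}

In this section and the next, $M$, $\varphi$, $A$ and $\eps$ are as in Theorem~\ref{thm-B}. Implied constants depend only on $A$ and $\eps$. A \emph{random projection} of $\varphi$ is a map $G=N^{-1/2}\,\Xi\varphi$, where $\Xi$ is an $N\times q$ matrix of independent standard Gaussian variables. We fix the two numbers
\[
b=10^4,\qquad T=1+4\cdot40^2 .
\]

\begin{definition}
A \emph{test} is an operator $\tau=\partial_\alpha\pm\partial_\beta$. The \emph{error} of a smooth map $f:M\to\RR^N$ at a site $s$ is
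\[
E_f(s)=\max\Big\{\eps,\ \max_\tau\big|\,|\tau f(s)|^2-|\tau\varphi(s)|^2\big|\Big\}.
\]
A tuple of sites $(s_1,\dots,s_k)$ is \emph{sparse} if all distances $d(s_i,s_j)$ are at most $R$, and $\sum_je^{-d(s_i,s_j)}\leq2$ for every $i$.
\end{definition}

Note that $E_f(s)$ is the maximum of $T$ quantities, namely $\eps$ and the numbers $\pm(|\tau f(s)|^2-|\tau\varphi(s)|^2)$. By \eqref{decay}, and by using the test $2\partial_\alpha$, we have
\begin{equation}\label{size}
|\partial_\alpha\varphi(s)|^2\leq A,\qquad|\partial_\alpha f(s)|^2\leq A+E_f(s)=O(E_f(s)).
\end{equation}

The next lemma is the reason why repairs do not accumulate errors. Blending in a proportion $p$ of new projections damps the old error by the factor $1-p$, and this gain pays for the new fluctuations, however small $p$ is.

\begin{lemma}\label{lem-blend}
There are $\lambda_*>0$ and $C_1>0$, depending only on $A$ and $\eps$, with the following property. Let $c$ and finitely many $a_z$ be smooth real functions on $M$ such that
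\begin{itemize}
\item $c^2+\sum_za_z^2=1$, and each point lies in the support of at most $b$ of the $a_z$;
\item their covariant derivatives of orders $1,2,3$ have norm at most $\gamma$, where $0\leq\gamma\leq1/(400b)$.
\end{itemize}
Let $f:M\to\RR^N$ be smooth, let $G_z$ be independent random projections, and put $f'=cf+\sum_za_zG_z$. Then for every sparse tuple $(s_1,\dots,s_k)$ and every $0<\lambda\leq\lambda_*$,
\[
\EE\exp\Big(\lambda N\sum_iE_{f'}(s_i)\Big)\leq T^k\exp\Big((1+C_1\gamma)\lambda N\sum_iE_i\Big),
\]
where $E_i=\eps$ if $c$ vanishes near the base point $x_i$ of $s_i$, and $E_i=E_f(s_i)$ otherwise.
\end{lemma}
\begin{proof}
Bound the exponential of each maximum $E_{f'}(s_i)$ by the sum of $T$ exponentials, and expand the product into $T^k$ terms. In a given term, the indices at which the quantity $\eps$ was chosen cause no difficulty, since $\eps\leq E_i$. We discard them, which leaves a sparse tuple. It remains to show, for given tests $\tau_i$ and signs $\sigma_i$, that
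\begin{equation}\label{goal}
\EE\exp\Big(\lambda N\sum_i\sigma_i\big(|\tau_if'(s_i)|^2-|\tau_i\varphi(s_i)|^2\big)\Big)\leq\exp\Big((1+C_1\gamma)\lambda N\sum_iE_i\Big).
\end{equation}

Write $\tau_if'(s_i)=U_i+Y_i$, where $U_i=\tau_i(cf)(s_i)$ is deterministic. The $N$ coordinates of $(\sqrt N\,Y_i)_i$ are independent centered Gaussian vectors, with the common covariance matrix
\[
Q_{ij}=\sum_z\big\langle\tau_i(a_z\varphi)(s_i),\ \tau_j(a_z\varphi)(s_j)\big\rangle .
\]
By the Leibniz rule, $\tau_i(a_z\varphi)(s_i)$ equals $a_z(x_i)\tau_i\varphi(s_i)$ plus at most $14$ terms of the form $\theta\,\partial_\alpha\varphi(s_i)$ with $|\theta|\leq\gamma$. It vanishes for all but $b$ values of $z$. Put $p_i=1-c(x_i)^2$. Summing over those values of $z$,
\[
\sum_z(2|a_z(x_i)|+14\gamma)^2\leq8p_i+400b\gamma^2\leq t_i:=8p_i+\gamma\leq9 .
\]
By \eqref{decay} and the Cauchy--Schwarz inequality, $|Q_{ij}|\leq Ae^{-d(s_i,s_j)}\sqrt{t_it_j}$. Since the tuple is sparse, this gives the inequalities of quadratic forms
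\begin{equation}\label{cov}
0\leq Q\leq2A\diag(t_i)\leq18A\cdot\mathrm{Id}.
\end{equation}
The Leibniz rule and \eqref{size} also give
\[
Q_{ii}=p_i|\tau_i\varphi(s_i)|^2+O(\gamma),\qquad|U_i|^2=(1-p_i)|\tau_if(s_i)|^2+O(\gamma E_i),
\]
and $|U_i|^2=O(E_i)$. These remain true when $c$ vanishes near $x_i$, because then $U_i=0$ and $p_i=1$. Consequently
\begin{equation}\label{mean}
\sigma_i\big(|U_i|^2+Q_{ii}-|\tau_i\varphi(s_i)|^2\big)\leq\big(1-p_i+O(\gamma)\big)E_i .
\end{equation}

The sum on the left of \eqref{goal} is the sum of the left sides of \eqref{mean}, plus $X_1+X_2$, where
\[
X_1=2\sum_i\sigma_i\langle U_i,Y_i\rangle,\qquad X_2=\sum_i\sigma_i\big(|Y_i|^2-Q_{ii}\big).
\]
By \eqref{cov}, the centered Gaussian variable $X_1$ has variance at most $8AN^{-1}\sum t_i|U_i|^2$. Hence
\[
\EE e^{2\lambda NX_1}\leq\exp\Big(16A\lambda^2N\sum_it_i|U_i|^2\Big).
\]
Let $\mu_j$ be the eigenvalues of $Q^{1/2}\diag(\sigma_i)Q^{1/2}$. By \eqref{cov} we have $|\mu_j|\leq18A$ and $\sum\mu_j^2\leq\tr Q^2\leq36A^2\sum t_i$. For $\lambda\leq1/(144A)$ we may use the inequality $-\log(1-x)\leq x+x^2$, valid for $|x|\leq1/2$, and obtain
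\[
\EE e^{2\lambda NX_2}=\prod_j\Big(e^{-2\lambda\mu_j}(1-4\lambda\mu_j)^{-1/2}\Big)^N\leq\exp\Big(8\lambda^2N\sum_j\mu_j^2\Big).
\]
Since $|U_i|^2=O(E_i)$ and $E_i\geq\eps$, the Cauchy--Schwarz inequality now yields
\[
\EE e^{\lambda N(X_1+X_2)}\leq\exp\Big(C_2\lambda^2N\sum_it_iE_i\Big)
\]
with $C_2=C_2(A,\eps)$. If $\lambda\leq\lambda_*:=\min\{1/(144A),1/(8C_2)\}$, the right side is at most $\exp(\lambda N\sum(p_i+\gamma)E_i)$. Together with \eqref{mean}, this proves \eqref{goal}.
\end{proof}

\section{Removing defects scale by scale}

We use the Lov\'asz local lemma in the following form \cite[Corollary 5.1.2]{Alon-Spencer}. Suppose that each of finitely many events has probability at most $1/(e\Delta)$, and is mutually independent of all but at most $\Delta-1$ of the others. Then with positive probability none of them occurs.

\begin{proof}[Proof of Theorem~\ref{thm-B}]
We prove the conclusion with $11\eps$ in place of $\eps$, which suffices.

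\smallskip\noindent\emph{Step 1. The scales.}
Let $\ell_0\geq10$ be a constant depending only on $A$ and $\eps$, to be fixed in Step~3. Put $\ell_j=100^j\ell_0$. We may assume $R\geq6\ell_0$. Let $J$ be the largest integer with $6\ell_J\leq R$. Since $b=100^2$,
\begin{equation}\label{top}
J\leq\log R,\qquad b^J\geq\Big(\frac R{600\ell_0}\Big)^2 .
\end{equation}
For $0\leq j\leq J$ let $\XC_j\subset M$ be a maximal set with mutual distances at least $\ell_j$. Every point of $M$ is within $\ell_j$ of $\XC_j$, and $|\XC_J|\leq V$. By \eqref{volume}, for $j\geq1$ a ball of radius $2\ell_j$ contains at most
\[
\Delta_j:=e^{4n\ell_j}
\]
points of $\XC_{j-1}$.

\smallskip\noindent\emph{Step 2. Averages over trees.}
Let $f:M\to\RR^N$ be smooth and $\lambda>0$. For $z\in\XC_0$, let $Z_0^\lambda(f,z)$ be the mean of $\exp(\lambda NE_f(s))$ over all sites based in $B(z,2\ell_0)$. The mean is taken with respect to the volume on the ball and the uniform measures on the unit spheres. For $j\geq1$ and $z\in\XC_j$ put
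\[
Z_j^\lambda(f,z)=\Delta_j^{-b}\sum_{(y_1,\dots,y_b)}\ \prod_{i=1}^bZ_{j-1}^\lambda(f,y_i),
\]
where the sum runs over the $b$-tuples in $\XC_{j-1}\cap B(z,2\ell_j)$ with mutual distances at least $10\ell_{j-1}$. By induction,
\begin{equation}\label{tree}
Z_j^\lambda(f,z)=\int\exp\Big(\lambda N\sum_{i=1}^{b^j}E_f(s_i)\Big)\,d\nu_{j,z},
\end{equation}
where $\nu_{j,z}$ is a measure of mass at most $1$, independent of $f$ and $\lambda$, on $b^j$-tuples of sites based in $B(z,3\ell_j)$.

These tuples are sparse. Indeed, their distances are at most $6\ell_J\leq R$. The sites are the leaves of a $b$-ary tree. For a given leaf, fewer than $b^h$ leaves have their lowest common ancestor with it at height $h$, and they are at distance at least $4\ell_{h-1}$ from it. Finally, $1+\sum_{h\geq1}b^he^{-4\ell_{h-1}}\leq2$.

\smallskip\noindent\emph{Step 3. Cutoff functions.}
Let $1\leq j\leq J$ and $\ell=\ell_{j-1}$. Suppose that $S\subset M$ is a finite set with fewer than $b$ points in every ball of radius $\ell_j=100\ell$. Fix a smooth function $\chi:\RR\to[0,1]$ that equals $1$ on $(-\infty,14]$ and $0$ on $[15,\infty)$. For $z\in S$ put
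\[
\psi_z=\chi\big(\ell^{-1}\log\cosh d(\cdot,z)\big),\qquad\psi=\prod_{z\in S}(1-\psi_z),\qquad\rho=\Big(\psi^2+\sum_{z\in S}\psi_z^2\Big)^{1/2}.
\]
The function $\psi_z$ is supported in the embedded ball $B(z,16\ell)$, is smooth, and equals $1$ on $B(z,14\ell)$. We have $\psi+\sum\psi_z\geq1$, with at most $b$ nonzero terms near any point, so $\rho^2\geq1/b$. Put $c=\psi/\rho$ and $a_z=\psi_z/\rho$. By Lemma~\ref{lem-kernel}, their covariant derivatives of orders $1,2,3$ have norm at most
\[
\gamma_j:=C_3/\ell_{j-1},
\]
where $C_3$ is absolute. We now fix $\ell_0$ so large that $C_3/\ell_0\leq1/(400b)$ and $\prod_{j\geq1}(1+C_1C_3/\ell_{j-1})\leq2$. Then Lemma~\ref{lem-blend} applies to $c$ and the $a_z$, with $\gamma=\gamma_j$.

\smallskip\noindent\emph{Step 4. The largest scale.}
Define $\lambda_j$ and $\beta_j$ by downward recursion:
\begin{align*}
\lambda_J&=\lambda_*,&\beta_J&=\lambda_*N\eps+\log T+b^{-J}\log V,\\
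\lambda_{j-1}&=\frac{\lambda_j}{1+C_1\gamma_j},&\beta_{j-1}&=\beta_j+\log T+3b^{-(j-1)}\log\Delta_j .
\end{align*}
We claim that for each $j=J,\dots,0$ there is a smooth map $f_j:M\to\RR^N$ with
\begin{equation}\label{claim}
Z_j^{\lambda_j}(f_j,z)\leq\exp(b^j\beta_j)\qquad\text{for all }z\in\XC_j .
\end{equation}
For $j=J$, apply Lemma~\ref{lem-blend} with $c=0$, a single function $a=1$, and $\gamma=0$. By \eqref{tree}, a random projection $G$ satisfies
\[
\EE\sum_{z\in\XC_J}Z_J^{\lambda_*}(G,z)\leq V\big(Te^{\lambda_*N\eps}\big)^{b^J}=\exp(b^J\beta_J).
\]
So some value of $G$ can serve as $f_J$.

\smallskip\noindent\emph{Step 5. From one scale to the next.}
Suppose that $f_j$ is given, with $j\geq1$. Put $\ell=\ell_{j-1}$, $k=b^{j-1}$ and $\Theta=\Delta_je^{k\beta_j}$. Call $y\in\XC_{j-1}$ a \emph{defect} if $Z_{j-1}^{\lambda_j}(f_j,y)>\Theta$. Let $S$ be a maximal set of defects with mutual distances at least $10\ell$.

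Every ball of radius $\ell_j$ contains fewer than $b$ points of $S$. Otherwise some ball $B(z,2\ell_j)$ with $z\in\XC_j$ would contain $b$ of them. This one tuple would contribute more than $\Delta_j^{-b}\Theta^b=\exp(b^j\beta_j)$ to $Z_j^{\lambda_j}(f_j,z)$, contrary to \eqref{claim}.

We can therefore take $c$ and $a_z$ from Step~3, and form the random map
\[
f'=cf_j+\sum_{z\in S}a_zG_z .
\]
Then for every $y\in\XC_{j-1}$,
\begin{equation}\label{expect}
\EE\,Z_{j-1}^{\lambda_{j-1}}(f',y)\leq T^k\Theta .
\end{equation}
If $y$ is not a defect, this holds because Lemma~\ref{lem-blend} and \eqref{tree} bound the left side by $T^kZ_{j-1}^{\lambda_j}(f_j,y)$. If $y$ is a defect, it is within $10\ell$ of $S$, so $c$ vanishes on a neighborhood of $B(y,3\ell)$. Then the lemma gives the bound $T^k\exp(\lambda_jN\eps k)$, which suffices since $\lambda_jN\eps\leq\beta_j$.

Let $\mathcal A_y$ be the event that $Z_{j-1}^{\lambda_{j-1}}(f',y)>e\Delta_jT^k\Theta$. By \eqref{expect} its probability is at most $1/(e\Delta_j)$. It depends only on the $G_z$ with $d(z,y)\leq19\ell$. Hence it is mutually independent of the events $\mathcal A_{y'}$ with $d(y,y')>38\ell$, and at most $\Delta_j-1$ points $y'\neq y$ fail this condition. By the local lemma, some value $f_{j-1}$ of $f'$ avoids all the events $\mathcal A_y$. Since
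\[
e\Delta_jT^k\Theta\leq\Delta_j^3\,T^ke^{k\beta_j}=e^{k\beta_{j-1}},
\]
this map satisfies \eqref{claim} for $j-1$.

\smallskip\noindent\emph{Step 6. The total cost.}
The number of leaves $b^j$ grows like the square of the radius $\ell_j$. Therefore the costs of the successive scales are summable, in spite of the exponential growth of balls:
\[
\sum_{j\geq1}3b^{-(j-1)}\log\Delta_j=12n\ell_0\sum_{j\geq1}100^{2-j}=O(n).
\]
By \eqref{top} we get $\beta_0=\lambda_*N\eps+O(n+\log R+R^{-2}\log V)$. If the constant $C$ of the theorem is large, then $\beta_0\leq2\lambda_*N\eps\leq4\lambda_0N\eps$, because $\lambda_0\geq\lambda_*/2$. Thus $f=f_0$ satisfies
\begin{equation}\label{average}
Z_0^{\lambda_0}(f,z)\leq e^{4\lambda_0N\eps}\qquad\text{for all }z\in\XC_0 .
\end{equation}
It remains to turn this bound on averages into a pointwise bound.

\smallskip\noindent\emph{Step 7. All directions.}
Let $\overline E(y)$ be the maximum of $E_f$ over the sites based at $y$, and put $\eta=\eps/(48A)$. By \eqref{size},
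\begin{equation}\label{norms}
\|\nabla^rf(y)\|^2\leq A+\overline E(y),\qquad\|\nabla^r\varphi(y)\|^2\leq A\qquad(0\leq r\leq3).
\end{equation}
Let $s$ be a site at $y$ where the maximum is attained. Let $s'$ be a site at $y$ whose three vectors are within $\eta$ of those of $s$. By multilinearity and \eqref{norms},
\[
\overline E(y)\leq E_f(s')+24\eta\big(2A+\overline E(y)\big)\leq E_f(s')+\eps+\tfrac12\overline E(y),
\]
so $\overline E(y)\leq4E_f(s')$. The unit sphere is covered by $(3/\eta)^n$ caps of radius $\eta$. Hence such sites $s'$ make up a proportion at least $(\eta/3)^{3n}$ of all sites at $y$.

Now fix $x\in M$, and choose $z\in\XC_0$ within $\ell_0$ of $x$. Let $w$ be uniformly distributed in the ball of radius $\eta$ in $T_xM$, and let $0<t\leq1$. By \eqref{volume}, and since $\exp_x$ expands volume, the point $\exp_x(tw)$ has density at most $(e^{2\ell_0}/(t\eta))^n$ with respect to the normalized volume of $B(z,2\ell_0)$. So \eqref{average} gives
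\[
\EE\exp\Big(\tfrac14\lambda_0N\,\overline E(\exp_xtw)\Big)\leq(C_4/t)^n\,e^{4\lambda_0N\eps},\qquad C_4=27e^{2\ell_0}\eta^{-4}.
\]
If $C$ is large, Jensen's inequality yields
\begin{equation}\label{jensen}
\EE\,\overline E(\exp_xtw)\leq16\eps+\frac{4n\log(C_4/t)}{\lambda_0N}\leq\eps\big(17+\log(1/t)\big).
\end{equation}

\smallskip\noindent\emph{Step 8. All points.}
Let $s$ be a site at $x$, and let $\tau$ be a test built from words of length at most $2$. Let $s_t$ be the parallel transport of $s$ along the geodesic $\exp_x(tw)$, and put $u(t)=|\tau f(s_t)|^2-|\tau\varphi(s_t)|^2$. By \eqref{norms},
\[
|u(1)|\leq\overline E(\exp_xw),\qquad|u'(t)|\leq8\eta\big(2A+\overline E(\exp_xtw)\big).
\]
Integrating in $t$, averaging over $w$ and using \eqref{jensen}, we obtain
\[
|u(0)|\leq17\eps+8\eta(2A+18\eps)\leq21\eps .
\]
Finally, $4\langle\partial_\alpha f,\partial_\beta f\rangle=|(\partial_\alpha+\partial_\beta)f|^2-|(\partial_\alpha-\partial_\beta)f|^2$, and likewise for $\varphi$. So the inner products for $f$ and for $\varphi$ differ at $s$ by at most $11\eps$.
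\end{proof}

\section{Negatively curved submanifolds}

We can now combine the preceding sections.

\begin{proof}[Proof of Theorem~\ref{thm-A}]
Let $\delta<1$ be given by Lemma~\ref{lem-gauss}. Put $A=A_0+A_1+1$, and let $C'$ be the constant of Theorem~\ref{thm-B} for $A$ and $\delta/3$. Let
\[
R=\max\big\{8(n+1)^2,\ C',\ \log(3A_1/\delta)\big\},
\]
and take $M$ and $\varphi$ from Proposition~\ref{prop-theta}. By Lemma~\ref{lem-kernel} and part (ii) of that proposition, $\varphi$ satisfies \eqref{decay}. By part (i) we may take $\log V\leq5R^2$. Hence Theorem~\ref{thm-B} applies with
\[
N=\max\big\{2n+1,\ \lceil C'(n+\log R+5)\rceil\big\}\leq Cn,
\]
where $C$ depends only on $\eps$. It gives a smooth map $f:M\to\RR^N$ with
\[
|\langle\partial_\alpha f(s),\partial_\beta f(s)\rangle-\kappa_{\alpha\beta}(s,s)|\leq\frac\delta3+A_1e^{-R}\leq\frac{2\delta}3
\]
for all sites and all words of length at most $2$.

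The same inequality holds for $f\circ\pi$, where $\pi:\widetilde M\to M$ is any finite cover. Since $N\geq2n+1$, embeddings are $C^2$-dense among the smooth maps $\widetilde M\to\RR^N$ \cite{Whitney}. An embedding close enough to $f\circ\pi$ satisfies the hypothesis of Lemma~\ref{lem-gauss}, and therefore has properties (1)--(3).

The covers defined by the groups $\Gamma(m')$, for multiples $m'$ of $m$, have injectivity radius tending to infinity with $m'$, by the first inequality in the proof of Proposition~\ref{prop-theta}(i). So their volumes are unbounded. Taking $\eps=1/2$ gives $e(n)\leq C_0n$, and the bound $e(n)\geq2n$ is the theorem of Chern--Kuiper and Otsuki.
\end{proof}

\begin{remark}
Shrink one of these submanifolds and place it in normal coordinates of an arbitrary Riemannian manifold. After rescaling, the induced metrics converge smoothly to the one induced from $\RR^N$. Hence every Riemannian manifold of dimension at least $C_0n$, for instance the round sphere, contains closed $n$-dimensional submanifolds of negative sectional curvature.
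\end{remark}

\begin{thebibliography}{99}

\bibitem{Alon-Spencer}
N.~Alon and J.~H. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem{Baraniuk-Wakin}
R.~G. Baraniuk and M.~B. Wakin, \emph{Random projections of smooth manifolds}, Found. Comput. Math. \textbf{9} (2009), 51--77.

\bibitem{Blanusa}
D.~Blanu\v{s}a, \emph{\"Uber die Einbettung hyperbolischer R\"aume in euklidische R\"aume}, Monatsh. Math. \textbf{59} (1955), 217--229.

\bibitem{Borel}
A.~Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

\bibitem{Chern-Kuiper}
S.-S. Chern and N.~H. Kuiper, \emph{Some theorems on the isometric imbedding of compact Riemann manifolds in Euclidean space}, Ann. of Math. (2) \textbf{56} (1952), 422--430.

\bibitem{Clarkson}
K.~L. Clarkson, \emph{Tighter bounds for random projections of manifolds}, Proc. 24th Annual Symposium on Computational Geometry, ACM, 2008, pp.~39--48.

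\bibitem{Faraut-Harzallah}
J.~Faraut and K.~Harzallah, \emph{Distances hilbertiennes invariantes sur un espace homog\`ene}, Ann. Inst. Fourier \textbf{24} (1974), no.~3, 171--217.

\bibitem{Gacs}
P.~G\'acs, \emph{Reliable cellular automata with self-organization}, J. Statist. Phys. \textbf{103} (2001), 45--267.

\bibitem{Gromov-PDR}
M.~Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{Gromov-lectures}
M.~Gromov, \emph{Lectures on immersions with controlled curvatures}, arXiv:2511.01796.

\bibitem{Gunther}
M.~G\"unther, \emph{Isometric embeddings of Riemannian manifolds}, Proc. International Congress of Mathematicians (Kyoto, 1990), Math. Soc. Japan, 1991, pp.~1137--1143.

\bibitem{Henke}
W.~Henke, \emph{Isometrische Immersionen des $n$-dim. hyperbolischen Raumes $H^n$ in $E^{4n-3}$}, Manuscripta Math. \textbf{34} (1981), 265--278.

\bibitem{JL}
W.~B. Johnson and J.~Lindenstrauss, \emph{Extensions of Lipschitz mappings into a Hilbert space}, Contemp. Math. \textbf{26} (1984), 189--206.

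\bibitem{Kotschick}
D.~Kotschick, \emph{Updates on Hirzebruch's 1954 problem list}, arXiv:1305.4623.

\bibitem{Krauthgamer-Lee}
R.~Krauthgamer and J.~R. Lee, \emph{The intrinsic dimensionality of graphs}, Combinatorica \textbf{27} (2007), 551--585.

\bibitem{LLL}
A.~K. Lenstra, H.~W. Lenstra, Jr., and L.~Lov\'asz, \emph{Factoring polynomials with rational coefficients}, Math. Ann. \textbf{261} (1982), 515--534.

\bibitem{Naor-Neiman}
A.~Naor and O.~Neiman, \emph{Assouad's theorem with dimension independent of the snowflaking}, Rev. Mat. Iberoam. \textbf{28} (2012), 1123--1142.

\bibitem{Nash}
J.~Nash, \emph{The imbedding problem for Riemannian manifolds}, Ann. of Math. (2) \textbf{63} (1956), 20--63.

\bibitem{Otsuki}
T.~Otsuki, \emph{On the existence of solutions of a system of quadratic equations and its geometrical application}, Proc. Japan Acad. \textbf{29} (1953), 99--100.

\bibitem{Rozendorn}
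E.~R. Rozendorn, \emph{On complete surfaces of negative curvature $K\leq-1$ in the Euclidean spaces $E_3$ and $E_4$}, Mat. Sb. (N.S.) \textbf{58} (1962), 453--478.

\bibitem{Siegel}
C.~L. Siegel, \emph{Indefinite quadratische Formen und Funktionentheorie. I}, Math. Ann. \textbf{124} (1951), 17--54.

\bibitem{Sznitman}
A.-S. Sznitman, \emph{Decoupling inequalities and interlacement percolation on $G\times\ZZ$}, Invent. Math. \textbf{187} (2012), 645--706.

\bibitem{Tompkins}
C.~Tompkins, \emph{Isometric embedding of flat manifolds in Euclidean space}, Duke Math. J. \textbf{5} (1939), 58--61.

\bibitem{Whitney}
H.~Whitney, \emph{Differentiable manifolds}, Ann. of Math. (2) \textbf{37} (1936), 645--680.

\end{thebibliography}

\end{document}
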